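\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\tJ}{\tilde J}
\newcommand{\hLG}{\widehat{LG}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[The WZW path integral]{The basic bundle gerbe and the \\ Wess--Zumino--Witten path integral on $SU(n)$}
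\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use the holonomy of the basic bundle gerbe to construct the path integral of the Wess--Zumino--Witten model with target $SU(n)$, at every level $k\geq 1$, on the disc and on the sphere. The regularised integral is a Gaussian expectation over piecewise smooth maps into the group. We prove that when the cutoff is removed, one annulus at a time, the renormalised expectations of products of matrix entries of the field converge to the correlation functions of the conformal field theory, structure constants included. The main tools are approximate Ward identities for a truncated Sugawara operator and a locality argument with free fermions.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Wess--Zumino--Witten model was introduced by Witten \cite{Wit} as an integral over maps $g$ from a Riemann surface $\Sigma$ to a compact Lie group $G$. For $G=SU(n)$ and a positive integer $k$, the level, its correlation functions are formally
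\begin{equation}
\label{eq:formal}
\int \prod_j g_{u_jv_j}(z_j)\,\exp\Big(-\frac{k}{8\pi}\int_\Sigma |g^{-1}dg|^2\Big)\Hol(g)\,Dg .
\end{equation}
Here $g_{uv}$ is a matrix entry of $g$ or $\bar g$, and $\Hol(g)$ is the holonomy of the $k$-th power of the basic gerbe, whose curvature is $2\pi i$ times the basic three-form
$$
\nu=-\frac{1}{24\pi^2}\tr(g^{-1}dg)^3 .
$$
Making sense of this holonomy was a principal reason for studying gerbes on Lie groups. Finite dimensional constructions were given by Gaw\c{e}dzki and Reis \cite{GR} and by Meinrenken \cite{Mei}, and Murray and Stevenson \cite{MS} wrote down a connection and curving on the unitary groups using the functional calculus. So the integrand of \eqref{eq:formal} is well understood. Our subject is the integral.

We begin with the earlier work on this question. The expected value of \eqref{eq:formal} has been known since Knizhnik and Zamolodchikov \cite{KZ} deduced it from the loop group symmetry. Felder, Gaw\c{e}dzki and Kupiainen \cite{FGK} interpreted the states as sections of a line bundle on the loop group $LG$, and \cite{Gaw} describes the resulting formal theory. The answer was later constructed rigorously from representation theory, without any integral, by Tsuchiya and Kanie \cite{TK}, Wassermann \cite{Was}, Huang and Kong \cite{HK} and Gui \cite{Gui}.

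On the probabilistic side, Brownian motion on $LG$ goes back to Malliavin \cite{Mal}. L\'eandre and his collaborators used it to define random surfaces in $G$ with a stochastic Wess--Zumino term (see the survey \cite{Lea}), keeping the spatial smoothing of the noise fixed. Pickrell \cite{Pic} raised questions about critical limits of such measures, and Rasmussen \cite{Ras} formally related the Sugawara construction to an infinite dimensional Brownian motion.

More recently Guillarmou, Kupiainen and Rhodes \cite{GKR} constructed the path integral for the non-compact target $SL(2,\CC)/SU(2)$, where the action is real. They note that a rigorous definition for a compact group, even $SU(2)$, is lacking. Baverez \cite{Bav1,Bav2} has since constructed measures with Kac--Moody symmetry and a non-abelian multiplicative chaos on the circle, but these do not give \eqref{eq:formal}.

We will show that, for all $n\geq2$ and $k\geq 1$, the integral \eqref{eq:formal} can be defined on the disc, with an arbitrary smooth boundary loop, and on the sphere, and that it has the predicted value. The regularised field is a random walk in $LG$, in which Fourier modes above a cutoff $N$ are damped. It is weighted by the holonomy of the gerbe and by a phase which produces the spatial part of the energy. The observables are the actual values $g_{uv}(z)$ of the field. Each is divided by a constant which does not depend on the other observables or on the boundary data. Our main result, Theorem~\ref{thm:main}, says that these integrals converge to the correlation functions of the conformal field theory. In particular the fusion rules, the conformal blocks and the coefficients with which the blocks are combined all come out of the integral. To our knowledge this is the first such result for a compact non-abelian target.

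The scope of the theorem should be kept in mind. The disc is divided into concentric annuli, with the marked points on distinct circles, and the cutoff is removed in one annulus at a time, starting with the innermost. We do not prove convergence when the same cutoff is used everywhere. Nor do we construct a limiting measure, or treat higher genus or other groups.

The proof is related to the Kondo problem. Multiplying by $g_{uv}(z)$ tensors a positive energy representation with an evaluation representation, so that the currents $J_m$ become $J_m+S$, where $S$ is a spin. The generator of the random walk is then a cutoff Kondo Hamiltonian, at the coupling for which Affleck and Ludwig \cite{AL} argued that the spin is absorbed and the spectrum is given by fusion. We prove a version of their prediction. The difficulty is that the vectors we need have norms tending to zero like a power of $N$, and every error has to be smaller still. This turns out to require that the conformal weight of the field be less than $1/2$, which holds at every level.

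The paper is arranged as follows. Section~\ref{sec:background} collects what we need about the gerbe and about primary fields. The regularised integral is defined in Section~\ref{sec:integral}, and in Section~\ref{sec:main} we state the theorem and reduce it to the case of one marked point. That case occupies the next three sections, which treat in turn the conformal blocks, their coefficients and the boundary loop. The operator estimates are proved in two appendices.

\section{Background material}
\label{sec:background}

Throughout $G=SU(n)$, its Lie algebra $\mathfrak g$ carries the inner product $\la X,Y\ra=-\tr XY$, and $\kappa=k+n$. Hermitian inner products are linear in the second variable.

\subsection{The basic bundle gerbe and the loop group}

By \cite[Theorem 5.1]{MS} the basic bundle gerbe has a connection and curving with three-curvature $2\pi i\nu$. Its $k$-th power transgresses to a circle bundle with connection on $LG=C^\infty(S^1,G)$, see \cite{Bry,GR}. A path in $LG$ is a map $g\colon[0,t]\times S^1\to G$, and parallel transport along it is the holonomy $\Hol(g)$ of the gerbe over the cylinder. With a suitable orientation convention the curvature is $2\pi ik\int\nu(\partial_\theta g,\cdot,\cdot)\,d\theta$. As $LG$ is connected and simply connected, the curvature determines the bundle with connection up to isomorphism.

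We use the following model for it \cite[Chapter 4]{PS}. Let $\hLG$ be the level $k$ central extension. Its Lie algebra is $L\mathfrak g\oplus i\RR$ with
$$
[\hat X,\hat Y]=\widehat{[X,Y]}-\frac{ik}{2\pi}\int_0^{2\pi}\la X,Y'\ra\, d\theta .
$$
Let $i\beta_L$ and $i\beta_R$ be the central components of the left and right Maurer--Cartan forms, and write $A=g^{-1}\partial_\theta g$. Then
\begin{equation}
\label{eq:beta}
\beta_R-\beta_L=\frac{k}{2\pi}\int\la A,g^{-1}dg\ra\, d\theta .
\end{equation}
On left invariant vector fields we have
$$
d\beta_L(X,Y)=\frac k{2\pi}\int\la X,Y'\ra ,\qquad d(\beta_R-\beta_L)(X,Y)=\frac k{2\pi}\int\big(\la A,[X,Y]\ra-2\la X,Y'\ra\big).
$$
So $\beta=\frac12(\beta_L+\beta_R)$ satisfies $d\beta(X,Y)=\frac{k}{4\pi}\int\la A,[X,Y]\ra=2\pi k\int\nu(A,X,Y)$. We may therefore identify $\Hol(g)$ with parallel transport in $\hLG$ for the connection $i\beta$.

\subsection{Positive energy representations and primary fields}
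\label{sec:primary}

We refer to \cite{GW,PS,Was} for the representation theory. Choose traceless Hermitian matrices $\tau^a$ forming an orthonormal basis for $\tr$, with $[\tau^a,\tau^b]=if^{abc}\tau^c$. Repeated indices $a,b,c$ are summed and $A\cdot B=A^aB^a$.

The irreducible positive energy representations $(\pi_\lambda,\cH_\lambda)$ of $\hLG$ are labelled by the \emph{admissible} signatures $\lambda$, those with $\lambda_1-\lambda_n\leq k$. The space $\cH_\lambda$ is graded by subspaces $\cH_\lambda(\ell)$, $\ell\geq0$, of dimension at most $Ce^{C\sqrt\ell}$, and $\cH_\lambda(0)$ is the irreducible $G$-module $V_\lambda$. We write $\cH^0_\lambda$ for their algebraic sum and $\Omega\in\cH_0(0)$ for the vacuum. The currents $J^a_m=d\pi(\tau^ae^{im\theta})$ satisfy $(J^a_m)^*=J^a_{-m}$ and
\begin{equation}
\label{eq:KM}
[J^a_l,J^b_m]=if^{abc}J^c_{l+m}+kl\,\delta^{ab}\delta_{l+m,0}.
\end{equation}
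The Sugawara operators
$$
L_0=\frac1\kappa\Big(\frac12J_0\cdot J_0+\sum_{l\geq1}J_{-l}\cdot J_l\Big),\qquad L_1=L_{-1}^*=\frac1\kappa\sum_{l\geq0}J_{-l}\cdot J_{l+1}
$$
satisfy $[L_l,J_m]=-mJ_{l+m}$, and $L_0$ is the grading operator up to a constant. For $X\in L\mathfrak g$ the operator $d\pi(X)$ is essentially skew-adjoint on every core for $L_0$.

Let $V$ be $\CC^n$ or its dual, and let $S^a$ be the action of $\tau^a$ on $V$. Then $S\cdot S=2\kappa h$, where
\begin{equation}
\label{eq:h}
h=\frac{n^2-1}{2n\kappa}\leq\frac12-\frac1{2n}.
\end{equation}
A \emph{primary field} of charge $V$ is a linear map $\Phi^{\mu\lambda}\colon\cH^0_\lambda\otimes V\to\prod_\ell\cH_\mu(\ell)$ intertwining $J_m+S$ with $J_m$ for all $m$. We write $\Phi(v)\xi=\Phi(\xi\otimes v)$ and let $\Phi_s(v)$ be the part of $\Phi(v)$ which lowers $L_0$ by $s$. Put
$$
\Phi(v,z)=\sum_s\Phi_s(v)z^{-s},\qquad \Phi^\dagger(v,z)=\sum_s\Phi_s(v)^*z^{s}.
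$$
The second of these is a primary field of the dual charge. We will use four known facts.

\smallskip
\noindent(P1) For admissible $\lambda,\mu$ a non-zero $\Phi^{\mu\lambda}$ exists exactly when $V_\mu\subset V_\lambda\otimes V$. It is unique up to a scalar, and its grade zero part maps $V_\lambda\otimes V$ onto $V_\mu$ \cite[\S25]{Was}.

\smallskip
\noindent(P2) Up to a scalar, each $\Phi^{\mu\lambda}$ is the compression of a free fermion field to two irreducible summands of the Fock space of $nk$ complex fermions. In particular the $\Phi_s(v)$ are bounded uniformly in $s$ \cite[\S25]{Was}.

\smallskip
\noindent(P3) Matrix coefficients of products of primary fields converge when the arguments decrease in modulus, and extend to multivalued holomorphic functions of distinct points of $\CC^\times$. Between vectors of grade zero they satisfy the Knizhnik--Zamolodchikov equations, a linear system of first order which is regular at distinct points \cite{KZ,TK,Gui}.

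\smallskip
\noindent(P4) For $f$ supported in an arc $I$ let $\Phi(f)=\int_I\Phi(f(\theta),e^{i\theta})\,d\theta$. This operator intertwines the von Neumann algebras generated by loops supported outside $I$. The operator $\Phi^{V0}(f)^*\Phi^{V0}(f)$ on $\cH_0$ belongs to the von Neumann algebra generated by loops supported in $I$, and Wassermann's \emph{transport formula} \cite[\S\S1, 31]{Was} states that
$$
\pi_\lambda\big(\Phi^{V0}(f)^*\Phi^{V0}(f)\big)=\sum_\mu d_{\mu\lambda}\,\Phi^{\mu\lambda}(f)^*\Phi^{\mu\lambda}(f)
$$
with constants $d_{\mu\lambda}>0$ independent of $f$.

\smallskip
We normalise the primary fields, up to phases, by requiring that
\begin{equation}
\label{eq:normalisation}
\Phi^{V0}(\Omega\otimes v)=e^{L_{-1}}v\quad\text{and}\quad d_{\mu\lambda}=1 .
\end{equation}
This is the normalisation in which the braiding matrices are unitary \cite{Gui}. The field $g$ of the conformal field theory is then $\sum\Phi^{\mu\lambda}\otimes\overline{\Phi^{\mu\lambda}}$, acting on $\bigoplus_\lambda\cH_\lambda\otimes\overline{\cH_\lambda}$. Its correlation functions are the single valued solutions of the Knizhnik--Zamolodchikov equations which define the diagonal model, see \cite{HK} and \cite[II, \S8.3]{Gui}.

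\section{The regularised path integral}
\label{sec:integral}

We use the coordinate $z=e^{-s+i\theta}$ on the punctured disc, so that the boundary is at $s=0$. For a positive integer $N$ put
$$
\alpha_l=\min(1,e^{1-|l|/N}),\qquad e_N=\frac{k(n^2-1)}{2\kappa}\sum_{l\geq1}l\alpha_l .
$$
Consider first a single \emph{layer} $[0,t]\times S^1$, with cutoff $N$, divided into $p$ steps. Let $X_1,Y_1,\dots,X_p,Y_p$ be independent centred Gaussian elements of $L\mathfrak g$ whose components in the basis $i\tau^a$ have covariance
$$
\EE\big[X^a(\theta)X^b(\theta')\big]=\frac{t}{p\kappa}\,\delta^{ab}\sum_{l\in\ZZ}\alpha_le^{il(\theta-\theta')} .
$$
Given a loop $\gamma$, define a piecewise smooth map $g\colon[0,t]\times S^1\to G$ by $g(0,\cdot)=\gamma$ and
$$
g\big((j-1+\sigma)t/p,\cdot\big)=e^{\sigma X_j}\,g\big((j-1)t/p,\cdot\big)\,e^{\sigma Y_j},\qquad 0\leq\sigma\leq1 .
$$
We also define
\begin{equation}
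\label{eq:Theta}
\Theta=\frac{k}{4\pi}\sum_{j=1}^p\int_0^1\!\!\int_0^{2\pi}\la g^{-1}\partial_\theta g,\;Y_j-g^{-1}X_jg\ra\,d\theta\,d\sigma .
\end{equation}

Now take $q$ consecutive layers with data $(t_j,N_j,p_j)$, the $j$-th ending at $s_j=t_1+\dots+t_j$. Run independent walks through them in succession, and let $\Theta$ be the sum of the phases \eqref{eq:Theta}. On the circle $s=s_j$ choose an angle $x_j$, a representation $V_j$ equal to $\CC$, $\CC^n$ or $(\CC^n)^*$, and vectors $u_j,v_j\in V_j$. We call the circle \emph{marked} if $V_j\neq\CC$. On an unmarked circle we take $u_j=v_j=1$. Finally choose a state for the inner end,
$$
\Psi(\hat g)=\la\xi,\pi_\lambda(\hat g)\xi'\ra,\qquad\xi,\xi'\in\cH_\lambda .
$$

\begin{definition}
For $\hat\gamma\in\hLG$ lying over the boundary loop $\gamma$, the \emph{regularised path integral} is
\begin{equation}
\label{eq:integral}
I(\hat\gamma)=e^{2\sum_jt_je_{N_j}}\;\EE\Big[\prod_{j=1}^q\la u_j,g(s_j,x_j)v_j\ra\;e^{i\Theta}\;\Psi\big(\Hol(g)\hat\gamma\big)\Big].
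\end{equation}
\end{definition}

The disc corresponds to $\Psi_0(\hat g)=\la\Omega,\pi_0(\hat g)\Omega\ra$, which is the $k$-th power of the Toeplitz determinant \cite{PS}. It is the amplitude of a small disc closing off the cylinder. Proposition~\ref{prop:FK} below shows that, in the limit $p\to\infty$, it does not matter where this disc is attached.

The following formal calculation, which is not used in the proofs, explains why \eqref{eq:integral} regularises \eqref{eq:formal}. Let $U$ and $U'$ be the velocities $pX_j/t$ and $pY_j/t$. Then $g^{-1}\partial_sg=U'+g^{-1}Ug$, and we put $B=U'-g^{-1}Ug$. If all $\alpha_l$ were $1$, the Gaussian density times $e^{i\Theta}$ would be
$$
\exp\iint\Big(-\frac{\kappa}{8\pi}\big(|g^{-1}\partial_sg|^2+|B|^2\big)+\frac{ik}{4\pi}\la g^{-1}\partial_\theta g,B\ra\Big)d\theta\,ds .
$$
Integrating out $B$ leaves the action $\frac1{8\pi}\iint\big(\kappa|g^{-1}\partial_sg|^2+k^2\kappa^{-1}|g^{-1}\partial_\theta g|^2\big)$. In the time variable $ks/\kappa$ this is exactly the energy in \eqref{eq:formal}. So the shift from $k$ to $k+n$ appears as a finite renormalisation of the unit of time.

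We now express a single layer in terms of operators. On $\cH_\lambda\otimes V$ let $\Pi(\hat g)=\pi_\lambda(\hat g)\otimes g(x)$. Its currents $\tJ_m=J_m+e^{imx}S$ again satisfy \eqref{eq:KM}. Define
$$
H=\frac1\kappa\Big(\frac12\tJ_0\cdot\tJ_0+\sum_{l\geq1}\alpha_l\,\tJ_{-l}\cdot\tJ_l\Big)\geq0 .
$$
The grading on $\cH_\lambda\otimes V$ and the operators $L_m$ always refer to the first factor. Expanding the products gives
\begin{equation}
\label{eq:expand}
\kappa H=\frac12J_0\cdot J_0+\sum_{l\geq1}\alpha_lJ_{-l}\cdot J_l+\sum_{l\in\ZZ}\alpha_le^{-ilx}S\cdot J_l+\text{const}.
\end{equation}
The first two terms preserve the grading. By \eqref{eq:KM} and the Cauchy--Schwarz inequality, the third is bounded relative to the square root of their sum. Hence $H$ is essentially self-adjoint on $\cH^0_\lambda\otimes V$ by the Kato--Rellich theorem.

\begin{proposition}
\label{prop:FK}
For a single layer,
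$$
\lim_{p\to\infty}I(\hat\gamma)=\big\la e^{-tH}(\xi\otimes u),\,\Pi(\hat\gamma)\,e^{-tH}(\xi'\otimes v)\big\ra ,
$$
and $I(\hat\gamma)$ is bounded uniformly in $p$ and $\hat\gamma$.
\end{proposition}
\begin{proof}
Lift the walk to $\hLG$, starting at $\hat\gamma$ and multiplying by $e^{\sigma\hat X_j}$ and $e^{\sigma\hat Y_j}$. The form $\beta_R$ vanishes on the part of the velocity coming from $X_j$, and $\beta_L$ vanishes on the part coming from $Y_j$. So by \eqref{eq:beta} the integral of $\beta$ along the lifted path is $\Theta$, and its endpoint is $e^{i\Theta}\Hol(g)\hat\gamma$. By independence,
$$
I(\hat\gamma)=e^{2te_N}\la\xi\otimes u,\,Q^p\,\Pi(\hat\gamma)\,Q^p\,(\xi'\otimes v)\ra,\qquad Q=\EE\big[\Pi(e^{\hat X_1})\big].
$$
The operator $Q$ is a self-adjoint contraction. Its derivative with respect to $t/p$ at zero, on $\cH_\lambda^0\otimes V$, is
$$
-\frac1{2\kappa}\sum_{l\in\ZZ}\alpha_l\tJ_{-l}\cdot\tJ_l=-(H+e_N).
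$$
Chernoff's product formula \cite{Che} now gives $Q^p\to e^{-t(H+e_N)}$ strongly.
\end{proof}

\section{The correlation functions}
\label{sec:main}

We renormalise the field by its one-point function. Let $\zeta_N(t)$ be $(2\sinh t)^{2h}$ times the limit as $p\to\infty$ of \eqref{eq:integral} for a single layer with $\hat\gamma=1$, $\Psi=\Psi_0$ and the observable $g_{11}$. By Proposition~\ref{prop:FK},
\begin{equation}
\label{eq:zeta}
\zeta_N(t)=(2\sinh t)^{2h}\,\|e^{-tH}(\Omega\otimes e_1)\|^2>0 .
\end{equation}
Put $\zeta_j=\zeta_{N_j}(t_j)$ if the $j$-th circle is marked, and $\zeta_j=1$ otherwise.

For a sequence $\boldsymbol\mu=(\mu_0,\dots,\mu_q)$ of admissible signatures with $\mu_q=\lambda$, define the conformal block
$$
F_{\boldsymbol\mu}(\mathbf v,\xi)=e^{-t_1L_0}\Phi^{\mu_0\mu_1}(v_1,e^{ix_1})\cdots e^{-t_qL_0}\Phi^{\mu_{q-1}\mu_q}(v_q,e^{ix_q})\,\xi\ \in\ \cH_{\mu_0}.
$$
At an unmarked circle $\Phi$ is the identity. When $\xi=\Omega$ this is the product $\Phi(v_1,z_1)\cdots\Phi(v_q,z_q)\Omega$ with $z_j=e^{-s_j+ix_j}$.

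We write $A\lesssim B$ if for each $\epsilon>0$ there is a constant $C_\epsilon$ with $A\leq C_\epsilon N^\epsilon B$ for all large $N$. Constants may depend on $n$, $k$, $t$ and on vectors or subspaces which are being held fixed, but never on $N$.

\begin{theorem}
\label{thm:main}
Let $n\geq2$ and $k\geq1$. Suppose that each layer ending in a marked circle has thickness at most $t_0=1/(20\sqrt n)$, and let $\xi,\xi'\in\cH^0_\lambda$. Then the following hold.

\noindent(a) For $0<t\leq t_0$ we have $N^{-3h}\lesssim\zeta_N(t)\lesssim N^{-2h}$.

\noindent(b) For every $\hat\gamma\in\hLG$,
$$
\lim_{N_1\to\infty}\lim_{p_1\to\infty}\cdots\lim_{N_q\to\infty}\lim_{p_q\to\infty}\frac{I(\hat\gamma)}{\zeta_1\cdots\zeta_q}
=\sum_{\boldsymbol\mu}\big\la F_{\boldsymbol\mu}(\mathbf u,\xi),\,\pi_{\mu_0}(\hat\gamma)\,F_{\boldsymbol\mu}(\mathbf v,\xi')\big\ra .
$$
For $\Psi=\Psi_0$ this is the correlation function of the $SU(n)$ level $k$ model on the disc with boundary loop $\gamma$.

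\noindent(c) Take $\Psi=\Psi_0$ and $\hat\gamma=1$, and move the boundary to infinity by adding unmarked layers at the outer end. Then the limit in (b) converges to the correlation function on the sphere,
$$
\sum_{\boldsymbol\mu\,:\,\mu_0=0}\overline{\la\Omega,F_{\boldsymbol\mu}(\mathbf u,\Omega)\ra}\,\la\Omega,F_{\boldsymbol\mu}(\mathbf v,\Omega)\ra .
$$
\end{theorem}

Notice that any marked points with distinct moduli can be accommodated by inserting unmarked circles, and that the limit does not depend on how this is done.

We prove the theorem one layer at a time, and for this we need a class of vectors which is preserved at each step. Let $\cA_\lambda=\bigcup_{\delta>0}\Dom(e^{\delta L_0})$. Call a finite dimensional subspace $E\subset\cA_\lambda$ \emph{stable} if it is invariant under the $J^a_m$ with $m\geq0$, and these operators are bounded on $E$ uniformly in $m$. Let $\cD_\lambda$ be the union of the stable subspaces. It is a vector space containing $\cH^0_\lambda$. It is invariant under all the currents, because \eqref{eq:KM} shows that $E+\sum_{a}\sum_{1\leq j\leq m}J^a_{-j}E$ is stable when $E$ is.

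For a single layer define
$$
R_N=\zeta_N(t)^{-1/2}e^{-tH},\qquad R(\xi\otimes v)=\bigoplus_\mu e^{-tL_0}\Phi^{\mu\lambda}(v,e^{ix})\xi .
$$
By (P2) the map $R$ takes $\cA_\lambda\otimes V$ into $\bigoplus_\mu\cA_\mu$. It satisfies
\begin{equation}
\label{eq:intertwine}
J_mR=e^{-mt}R\tJ_m ,
\end{equation}
so it takes $\cD_\lambda\otimes V$ into $\bigoplus_\mu\cD_\mu$. We write $\pi=\bigoplus_\mu\pi_\mu$.

\begin{proposition}
\label{prop:one}
Let $V$ be $\CC^n$ or its dual and let $0<t\leq t_0$. For $w,w'\in\cD_\lambda\otimes V$ and $\hat\gamma\in\hLG$,
$$
\lim_{N\to\infty}\la R_Nw,\Pi(\hat\gamma)R_Nw'\ra=\la Rw,\pi(\hat\gamma)Rw'\ra .
$$
\end{proposition}

Let us deduce Theorem~\ref{thm:main}. Part (a) is contained in Proposition~\ref{prop:estimates} below. For (b), consider functions on $\hLG$ which are finite sums of matrix coefficients of vectors in the spaces $\cD_\lambda$. Propositions~\ref{prop:FK} and \ref{prop:one} show that the limits $p_q\to\infty$ and $N_q\to\infty$ in the innermost layer turn such a function into another, by applying $R$ to the vectors. Both limits are bounded uniformly in $\hat\gamma$, since $\|R_Nw\|$ converges. The same is true for an unmarked layer, where $H=L_0$ on grades at most $N$ and so $e^{-tH}\to e^{-tL_0}$ strongly. The remaining layers amount to integration against a finite measure, so dominated convergence applies, and (b) follows by induction on $q$. Adding unmarked layers of total thickness $s$ at the outer end replaces $F_{\boldsymbol\mu}$ by $e^{-sL_0}F_{\boldsymbol\mu}$. Letting $s\to\infty$ gives (c).

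It remains to prove Proposition~\ref{prop:one}. Complex conjugation is an automorphism of $G$ exchanging $\CC^n$ with its dual, and $e^{ixL_0}$ implements rotations. So from now on we take
$$
V=\CC^n,\qquad x=0,\qquad\tJ_m=J_m+S,\qquad T=2t\leq2t_0 .
$$

\section{Approximate Ward identities}
\label{sec:ward}

The analysis rests on the following estimates, which are proved in Appendix~\ref{app:A}.

\begin{proposition}
\label{prop:estimates}
The following hold for large $N$, uniformly in $0<s\leq1$ and in $\delta$, $m$, $\ell$, $w$.

\noindent(a) If $0<\delta\leq N^{-3/2}$ then $\|e^{\delta L_0}e^{-sH}w\|\leq C\|e^{\delta L_0}w\|$.

\noindent(b) If $1\leq m\leq N$ then $\|\tJ_me^{-sH}-e^{-ms}e^{-sH}\tJ_m\|\leq Cm/N$ on $\cA_\lambda\otimes V$.

\noindent(c) If $w$ has grade at most $\ell$ then $\|e^{-sH}w\|\lesssim e^{C\sqrt\ell}(Ns)^{-h}\|w\|$.

\noindent(d) If $\lambda=0$ then $N^{-3h/2}\lesssim\|e^{-sH}(\Omega\otimes e_1)\|$.
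\end{proposition}

Let $R^\mu$ be the component of $R$ in $\cH_\mu$. We wish to compare the Hermitian forms
$$
K_\lambda(w,w')=\la w,e^{-TH}w'\ra\quad\text{and}\quad K_{\mu\lambda}(w,w')=\la R^\mu w,R^\mu w'\ra
$$
on $\cD_\lambda\otimes V$. All of them are $G$-invariant. By \eqref{eq:intertwine} each $K_{\mu\lambda}$ satisfies the \emph{Ward identity}
\begin{equation}
\label{eq:ward}
B(\tJ^a_{-m}w,w')=e^{-mT}B(w,\tJ^a_mw'),\qquad m\geq1 .
\end{equation}
The form $K_\lambda$ satisfies it approximately. Indeed, if $Y$ denotes the operator in Proposition~\ref{prop:estimates}(b) for $s=t$, then
$$
\tJ_me^{-TH}-e^{-mT}e^{-TH}\tJ_m=Ye^{-tH}+e^{-mt}e^{-tH}Y .
$$
Let $E$ be stable. Summing Proposition~\ref{prop:estimates}(c) over the grades gives $\|e^{-tH}w'\|\lesssim N^{-h}\|w'\|$ on $E\otimes V$. So if $w$ has grade at most $\ell$, $w'\in E\otimes V$ and $1\leq m\leq N$, then
\begin{equation}
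\label{eq:defect}
\big|K_\lambda(\tJ_{-m}w,w')-e^{-mT}K_\lambda(w,\tJ_mw')\big|\lesssim N^{-1-h}\,m\,e^{C\sqrt\ell}\,\|w\|\|w'\| .
\end{equation}
By \eqref{eq:h} the factor $N^{-1-h}$ is smaller than $\zeta_N(t)$ by a power of $N$.

\begin{lemma}
\label{lem:dense}
For every $t>0$ the space $R(\cH^0_\lambda\otimes V)$ is dense in $\bigoplus_\mu\cH_\mu$.
\end{lemma}
\begin{proof}
Let $\Phi=\bigoplus_\mu\Phi^{\mu\lambda}$, and let $\mathcal N$ be the space of $\eta\in\bigoplus\cA_\mu$ which annihilate the range of $\Phi$. It suffices to show that $\mathcal N=0$. This space is invariant under the currents, hence under $L_0$. So for $\eta\in\mathcal N$ the function $\la e^{zL_0}\eta,\Phi w\ra$ vanishes near $z=0$, and therefore on the half-plane $\re z\leq0$. It follows that $\mathcal N$ contains the homogeneous components of its elements. If it were non-zero it would contain one of the inequivalent irreducible modules $\cH^0_\mu$, contradicting $\Phi^{\mu\lambda}\neq0$.
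\end{proof}

The next lemma says that \eqref{eq:ward} determines a form from its values in grade zero, with only a polynomial loss.

\begin{lemma}
\label{lem:recursion}
Let $E$ be stable and let $B$ be a sesquilinear form on $(\cH^0_\lambda\otimes V)\times(E\otimes V)$. Let $w$ and $w'\in E\otimes V$ denote unit vectors. Suppose that $|B(w,w')|\leq\epsilon$ when $w$ has grade zero, and that \eqref{eq:ward} holds up to an error $\epsilon$ when $m$ and the grade of $w$ are at most $\ell_0$. Then $|B(w,w')|\leq C(1+\ell_0)^C\epsilon$ when $w$ has grade at most $\ell_0$.
\end{lemma}
\begin{proof}
The operator $D=\sum_{m\geq1}J_{-m}\cdot J_m=\kappa L_0-\frac12J_0\cdot J_0$ is positive definite on each positive grade, by irreducibility. The weights of $\cH_\lambda(\ell)$ have squared length at most $|\lambda|^2+2k\ell$ \cite[Proposition 11.4]{Kac}, so $D\geq n\ell-O(\sqrt\ell)$ there. Hence $D\geq\ell/C$ on grade $\ell\geq1$.

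For a unit vector $w$ of grade $\ell$ put $w^a_m=J^a_mD^{-1}w$, which has grade $\ell-m$. Then
$$
w=\sum_{m=1}^\ell(\tJ^a_{-m}-S^a)w^a_m,\qquad\sum_{m,a}\|w^a_m\|^2=\la w,D^{-1}w\ra\leq C/\ell .
$$
Let $b_\ell$ be the supremum of $|B(w,w')|$ over unit vectors with $w$ of grade $\ell$. The $\tJ_m$ with $m\geq1$ are uniformly bounded on $E\otimes V$. So \eqref{eq:ward} and the Cauchy--Schwarz inequality give
$$
b_\ell^2\leq\frac C\ell\sum_{j<\ell}b_j^2+C\epsilon^2\qquad(1\leq\ell\leq\ell_0).
$$
Since $\prod_{j\leq\ell}(1+C/j)$ grows polynomially, the result follows.
\end{proof}

For a family $c=(c_{\mu\lambda})$ of real numbers write $K^c_\lambda=\sum_\mu c_{\mu\lambda}K_{\mu\lambda}$. If $K^c_\lambda$ vanishes on $V_\lambda\otimes V$, then by Lemma~\ref{lem:recursion} with $\epsilon=0$, applied in each variable in turn, it vanishes on $\cH^0_\lambda\otimes V$. By Lemma~\ref{lem:dense} we conclude that
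\begin{equation}
\label{eq:independent}
\text{the restrictions of the $K_{\mu\lambda}$ to $V_\lambda\otimes V$ are linearly independent.}
\end{equation}

\begin{proposition}
\label{prop:blocks}
There is a bounded family $c=c(N)$ such that for every stable $E$, every $w'\in E\otimes V$ and every $w$ of grade at most $\ell$,
$$
|(K_\lambda-K^c_\lambda)(w,w')|\lesssim N^{-1-h}e^{C\sqrt\ell}\|w\|\|w'\| .
$$
In particular $|(K_\lambda-K^c_\lambda)(w,w')|\lesssim N^{-1-h}$ for fixed $w,w'\in\cD_\lambda\otimes V$.
\end{proposition}
\begin{proof}
The $G$-module $V_\lambda\otimes V$ is multiplicity free. If all its summands are admissible, then by \eqref{eq:independent} the $K_{\mu\lambda}$ are a basis of the invariant Hermitian forms on it.

Otherwise $\lambda_1-\lambda_n=k$, and exactly one summand is not admissible. In this case the highest weight vector $\xi_\lambda$ is annihilated by the current $d\pi(E_{1n}e^{-i\theta})$. So \eqref{eq:ward} implies
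$$
B(\xi_\lambda\otimes e_1,\xi_\lambda\otimes e_1)=e^{-T}B(\xi_\lambda\otimes e_n,\xi_\lambda\otimes e_n).
$$
This equation defines a hyperplane in the space of invariant forms, as the inner product does not satisfy it. The $K_{\mu\lambda}$ are a basis of the hyperplane, and by \eqref{eq:defect} the distance of $K_\lambda$ from it is $\lesssim N^{-1-h}$.

In both cases we can choose bounded $c_{\mu\lambda}$ so that $\Delta=K_\lambda-K^c_\lambda$ is $\lesssim N^{-1-h}$ on $V_\lambda\otimes V$. For $\ell>N$ the asserted estimate is trivial, since $|\Delta(w,w')|\leq C(1+\ell)\|w\|\|w'\|$ by (P2). For $\ell\leq N$ we use Lemma~\ref{lem:recursion} and \eqref{eq:defect}. Taking first the stable subspace $V_\lambda$, we obtain the estimate when $w'$ has grade zero. Summing over the grades of a vector in $E\otimes V$, which decay exponentially, and using that $\Delta$ is Hermitian, we obtain it when $w$ has grade zero and $w'\in E\otimes V$. A second application of the lemma gives the general case. The last assertion follows by summing over grades once more.
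\end{proof}

By \eqref{eq:normalisation} we have $K_{V0}(\Omega\otimes e_1,\Omega\otimes e_1)=e^{-hT}(1-e^{-T})^{-2h}=(2\sinh t)^{-2h}$. Comparing with \eqref{eq:zeta} and using Proposition~\ref{prop:estimates}(d), we find that
\begin{equation}
\label{eq:cV0}
c_{V0}(N)/\zeta_N(t)\to1 .
\end{equation}

\section{The structure constants}
\label{sec:constants}

The Ward identities say nothing about the relative sizes of the $c_{\mu\lambda}$. To find them we use the fact that the field is inserted at one point of the circle, so that a second primary field can be moved through the layer on the opposite side without meeting it. We concentrate the second field near $-1$ by means of the test function
$$
f(z)=\sum_{r\in\ZZ+\frac12}f_rz^r=z^{1/2}\rho(z)^M,\qquad\rho(z)=\frac{2-z-z^{-1}}4 .
$$
For $0\leq s\leq T$ and $M=\lfloor\log N\rfloor$ we have
\begin{equation}
\label{eq:l1}
\sum_r|f_r|e^{rs}=e^{s/2}\cosh^{2M}(s/2)\leq CN^{T^2/4}.
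\end{equation}

Let $\phi$ be a non-zero primary field of charge $\CC^n$ from $\cH_\lambda$ to $\cH_{\lambda'}$. Its modes are $\phi_{r+\sigma}(u)$ with $r\in\ZZ+\frac12$, for a real number $\sigma$ which is fixed in Appendix~\ref{app:B}. Fix $u\in\CC^n$, $w\in V_{\lambda'}\otimes V$ and $w'\in V_\lambda\otimes V$. For a family of forms $B=(B_\lambda)$ define
$$
\Gamma_M(B)=\sum_rf_r\Big(B_{\lambda'}\big(w,\phi_{r+\sigma}(u)w'\big)-e^{(r+\sigma)T}B_\lambda\big(\phi_{r+\sigma}(u)^*w,w'\big)\Big).
$$

\begin{proposition}
\label{prop:probe}
If $M=\lfloor\log N\rfloor$ then $|\Gamma_M(K)|\lesssim N^{-1/2-2h+T^2/4}$.
\end{proposition}

The proof is given in Appendix~\ref{app:B}. We next find out what such a bound says about the forms $K^c$. Let $\mathbf 1$ denote the family with all $c_{\mu\lambda}=1$.

\begin{lemma}
\label{lem:unique}
The limit $\Gamma(c)=\lim_{M\to\infty}\sqrt{\pi M}\,\Gamma_M(K^c)$ exists. It vanishes for all choices of $\phi,u,w,w'$ if and only if $c$ is a multiple of $\mathbf 1$.
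\end{lemma}
\begin{proof}
Consider the series
$$
A_-(z)=\sum_sK^c_{\lambda'}(w,\phi_s(u)w')z^{-s},\qquad A_+(z)=\sum_se^{sT}K^c_\lambda(\phi_s(u)^*w,w')z^{-s},
$$
which converge for $0<|z|<1$ and $|z|>e^T$ respectively. Take $w=\xi\otimes v$ and $w'=\xi'\otimes v'$, and write
$$
O_\lambda(z_1,z_2)=\sum_\mu c_{\mu\lambda}\Phi^{\mu\lambda\,\dagger}(v,z_1)\Phi^{\mu\lambda}(v',z_2).
$$
Then
\begin{align*}
A_-(z)&=\la e^{-TL_0}\xi,\,O_{\lambda'}(e^T,1)\phi(u,z)\xi'\ra,\\
A_+(z)&=\la e^{-TL_0}\xi,\,\phi(u,z)O_\lambda(e^T,1)\xi'\ra .
\end{align*}
By (P3) both continue analytically to the unit circle minus $1$, where we use the same branch of $z^\sigma$ for each.

Now $\Gamma_M(K^c)$ is the difference of the integrals of $\rho(z)^Mz^{1/2+\sigma}A_\mp(z)\,dz/2\pi iz$ over a small and a large circle. Deform both contours to the unit circle, except for detours along $|z-1|=\frac12$, one inside and one outside, which avoid the segment $[1,e^T]$. On the new contours $|\rho|<1$ except at $z=-1$. Laplace's method shows that $\Gamma(c)$ exists and is a non-zero multiple of $A_-(-1)-A_+(-1)$.

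Suppose $c=\mathbf 1$. By (P4) and polarisation, the smeared operators satisfy $O_{\lambda'}\phi=\phi\,O_\lambda$ when $z_1,z_2$ range over a small arc around $1$ and $z$ over a small arc around $-1$. So the two analytic functions of $(z_1,z_2,z)$ agree on an open subset of the torus. Continuing to $(z_1,z_2)=(e^T,1)$, with $z$ near $-1$, gives $\Gamma(\mathbf 1)=0$.

Conversely suppose that all the $\Gamma(c)$ vanish. Subtracting a multiple of $\mathbf 1$ we may assume that $c_{V0}=0$, and we must show that $c=0$. Suppose $c_{\mu\lambda}=0$ for some $\lambda$ and all $\mu$, and let $\lambda'$ be an admissible signature obtained by adding a box to $\lambda$. Then $A_+=0$, so $A_-(-1)=0$ for all $u,w,w'$. By the Knizhnik--Zamolodchikov equation in $z$, the function $A_-$ vanishes identically. Its leading coefficient at $z=0$, together with (P1), shows that $K^c_{\lambda'}$ vanishes on $V_{\lambda'}\otimes V$. By \eqref{eq:independent} all $c_{\mu\lambda'}$ are zero. Every admissible signature is reached from $0$ by adding boxes in this way, so $c=0$.
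\end{proof}

\begin{proposition}
\label{prop:gram}
For $w,w'\in\cD_\lambda\otimes V$ we have $\la R_Nw,R_Nw'\ra\to\la Rw,Rw'\ra$.
\end{proposition}
\begin{proof}
Take $M=\lfloor\log N\rfloor$. The vectors occurring in $\Gamma_M$ have grade at most $M+C$ and bounded norm. So Proposition~\ref{prop:blocks} and \eqref{eq:l1} give $|\Gamma_M(K-K^c)|\lesssim N^{-1-h+T^2/4}$. Together with Proposition~\ref{prop:probe} this yields
$$
|\Gamma_M(K^{c(N)})|\lesssim N^{-3h}\,N^{-(1/2-h-T^2/4)} .
$$
By \eqref{eq:h} and the choice of $t_0$ we have $\frac12-h-\frac14T^2\geq\frac1{2n}-\frac1{400n}>0$. Let $|c|=\max|c_{\mu\lambda}|$. Then $N^{-3h}\lesssim|c(N)|$ by \eqref{eq:cV0}, so $\sqrt M\,\Gamma_M(K^{c(N)})/|c(N)|\to0$.

By Lemma~\ref{lem:unique} every limit point of $c(N)/|c(N)|$ is a multiple of $\mathbf 1$. Hence $c_{\mu\lambda}/c_{V0}\to1$ for all $\lambda$ and $\mu$. Now divide the estimate of Proposition~\ref{prop:blocks} by $\zeta_N(t)$ and use \eqref{eq:cV0}.
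\end{proof}

\section{The dependence on the boundary loop}
\label{sec:boundary}

Proposition~\ref{prop:gram} is the case $\hat\gamma=1$ of Proposition~\ref{prop:one}. We pass to a general loop by a Trotter--Kato argument.

For $y_N\in\cH_\lambda\otimes V$ and $y\in\bigoplus_\mu\cH_\mu$ write $y_N\rightsquigarrow y$ if for each $\epsilon>0$ there is $w\in\cD_\lambda\otimes V$ with
$$
\|y-Rw\|<\epsilon\quad\text{and}\quad\limsup_N\|y_N-R_Nw\|<\epsilon .
$$
This relation is linear, and by Proposition~\ref{prop:gram} inner products converge under it. So it is enough to show that $y_N\rightsquigarrow y$ implies $\Pi(\hat\gamma)y_N\rightsquigarrow\pi(\hat\gamma)y$. As $\hLG$ is generated by its centre and by exponentials, we may take $\hat\gamma=e^{\hat X}$ with $X\in L\mathfrak g$. Put $A=d\Pi(X)$ and $A_\infty=d\pi(X)$.

Fix $w\in\cD_\lambda\otimes V$. We have $\zeta_N(t)^{-1/2}\lesssim N^{3h/2}$ and $3h/2<3/4$. So Proposition~\ref{prop:estimates}(b), its adjoint and \eqref{eq:intertwine} show that
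$$
\tJ_mR_Nw\rightsquigarrow J_mRw\qquad\text{for each }m\in\ZZ .
$$
Moreover $\|\tJ_mR_Nw\|\leq C(1+|m|)^2$ uniformly in $N$. For $0\leq m\leq N$ this follows from Proposition~\ref{prop:estimates}(b), because the $\tJ_mw$ form a bounded set in a finite dimensional space. For $m>N$ it follows from Proposition~\ref{prop:estimates}(a), which gives $\|(1+L_0)^{1/2}e^{-tH}w\|\leq CN^{3/4}$. For $m<0$ it then follows from \eqref{eq:KM}. The Fourier coefficients of $X$ decrease rapidly, so
\begin{equation}
\label{eq:generator}
(1\pm A)R_Nw\rightsquigarrow(1\pm A_\infty)Rw .
\end{equation}

Lemma~\ref{lem:dense}, applied with $t/2$ in place of $t$, shows that $R(\cD_\lambda\otimes V)$ is a core for $L_0$, and hence for $A_\infty$. So the vectors on the right of \eqref{eq:generator} are dense. Since the resolvents are contractions, $y_N\rightsquigarrow y$ implies $\varphi(A)y_N\rightsquigarrow\varphi(A_\infty)y$ for $\varphi(z)=(1\pm z)^{-1}$. By the Stone--Weierstrass theorem the same holds for every $\varphi\in C_0(i\RR)$. Taking $\varphi(z)=e^z/(1+z)$ and using \eqref{eq:generator} gives $e^AR_Nw\rightsquigarrow e^{A_\infty}Rw$, and the claim follows by unitarity. This proves Proposition~\ref{prop:one}, and with it Theorem~\ref{thm:main}.

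\appendix

\section{Proof of Proposition~\ref{prop:estimates}}
\label{app:A}

We write $w_s=e^{-sH}w$. We will use repeatedly that $0\leq\alpha_l-\alpha_{l+m}\leq\alpha_lm/N$ for $l,m\geq0$, and that $\alpha_l\leq e\,\alpha_{l+m}$ if also $m\leq N$.

\subsection*{Part (a)}
This is an Agmon type estimate. Let $\omega(E)=e^{\delta\min(E,E_0)}$, and write $\omega=\omega(L_0)$ and $\omega_l=\omega(L_0)/\omega(L_0+l)$. The operator $\omega$ is bounded and preserves the domain of $H$. Only the terms $S\cdot J_l$ in \eqref{eq:expand} change the grade, so
$$
\re\la y,\omega H\omega^{-1}y\ra-\la y,Hy\ra=\frac1\kappa\sum_{l\geq1}\alpha_l\re\la y,(\omega_l+\omega_l^{-1}-2)\,S\cdot J_ly\ra .
$$
We have $\|\omega_l+\omega_l^{-1}-2\|\leq(\delta l)^2e^{\delta l}$ and $J_l=\tJ_l-S$. By the Cauchy--Schwarz inequality the right hand side is at most
$$
C\delta^2\big(N^{5/2}\|H^{1/2}y\|\|y\|+N^3\|y\|^2\big)\leq\la y,Hy\ra+C\|y\|^2
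$$
in absolute value. Taking $y=\omega w_s$ gives $\frac d{ds}\|\omega w_s\|^2\leq C\|\omega w_s\|^2$. Now let $E_0\to\infty$.

In particular, for $w\in\cA_\lambda\otimes V$ the vector $w_s$ stays in $\cA_\lambda\otimes V$. By interpolation it is differentiable in $s$ in the graph norm of every power of $L_0$. This justifies the formal manipulations in the rest of the paper.

\subsection*{Part (b)}
Let $1\leq m\leq N$ and put $X_l=if^{abc}\tJ^a_{-l}\tJ^c_{l+m}$. Since $\kappa H$ differs from $\frac12\sum_{l\in\ZZ}\alpha_l\tJ_{-l}\cdot\tJ_l$ by a constant, \eqref{eq:KM} gives
$$
\kappa[H,\tJ^b_m]=-km\tJ^b_m+\frac12\sum_{l\in\ZZ}(\alpha_l-\alpha_{l+m})X_l,\qquad X_l+X_{-l-m}=2n\tJ^b_m .
$$
The coefficient $\alpha_l-\alpha_{l+m}$ is odd under $l\mapsto-l-m$, vanishes for $-m\leq l\leq0$, and has sum $m$ over $l\geq0$. Therefore
$$
[H,\tJ^b_m]=-m\tJ^b_m+Z,\qquad Z=\frac1\kappa\sum_{l\geq1}(\alpha_l-\alpha_{l+m})X_l .
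$$
Each $X_l$ here is a creation operator times an annihilation operator, so
$$
|\la y,Zy'\ra|\leq\frac{Cm}N\|H^{1/2}y\|\|H^{1/2}y'\| .
$$
The vector $y_s=\tJ^b_mw_s-e^{-ms}e^{-sH}\tJ^b_mw$ satisfies $y_0=0$ and $\dot y_s=-(H+m)y_s+Zw_s$. Hence
$$
\frac d{ds}\|y_s\|^2\leq-2\|H^{1/2}y_s\|^2+\frac{Cm}N\|H^{1/2}y_s\|\|H^{1/2}w_s\|\leq\frac{Cm^2}{N^2}\|H^{1/2}w_s\|^2 .
$$
As $\int_0^\infty\|H^{1/2}w_s\|^2ds\leq\frac12\|w\|^2$, this proves (b).

\subsection*{Part (c)}
Let $Q$ be the projection onto grades at most $\ell$. Its rank $d$ is at most $Ce^{C\sqrt\ell}$. Put $\Xi(s)=\|e^{-sH}Q\|_2^2$, where $\|\cdot\|_2$ is the Hilbert--Schmidt norm. This is a decreasing function with $\Xi(0)=d$.

For $m>\ell$ we have $\tJ_mQ=QS$, and $\sum_a\|e^{-sH}QS^a\|_2^2=2\kappa h\,\Xi(s)$. So for small $\epsilon>0$ and $\ell<m\leq N$, part (b) gives
$$
\sum_a\|\tJ^a_me^{-sH}Q\|_2^2\geq(1-\epsilon)\,2\kappa h\,e^{-2ms}\,\Xi(s)-C_\epsilon\,d\,m^2/N^2 .
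$$
Suppose that $1/(\epsilon N)\leq s\leq\epsilon/(\ell+1)$, and sum over $\ell<m\leq1/(\epsilon s)$. The sum of the $e^{-2ms}$ is at least $(1-3\epsilon)/2s$. Since $\Xi'=-2\|H^{1/2}e^{-sH}Q\|_2^2$, we obtain
$$
\Xi'(s)\leq-\frac{2h'}s\,\Xi(s)+\frac{C_\epsilon\,d}{N^2s^3},\qquad h'=(1-\epsilon)(1-3\epsilon)h .
$$
Multiply by $s^{2h'}$ and integrate from $1/(\epsilon N)$. This gives $\Xi(s)\leq C_\epsilon\,d\,(Ns)^{-2h'}$, which is also trivially true for $s\leq1/(\epsilon N)$. By monotonicity $\Xi(s)\leq C_\epsilon\,d\,(\ell+1)(Ns)^{-2h'}$ for all $s\leq1$. As $\epsilon$ is arbitrary, (c) follows.

\subsection*{Part (d)}
For $\eta\in V=\cH_V(0)$ consider the functional $\Lambda_\eta(w)=\la\eta,\Phi^{V0}w\ra$ on $\cA_0\otimes V$. As $\Phi^{V0}$ is an intertwiner, $\Lambda_\eta(\tJ_{-m}w)=0$ for $m\geq1$ and $\Lambda_\eta(Hw)=h\Lambda_\eta(w)$. So for $w=\Omega\otimes e_1$,
\begin{equation}
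\label{eq:Lambda}
\Lambda_{e_1}(w_s)=e^{-hs}.
\end{equation}

Let $y^\eta_\ell$ be the vector representing $\Lambda_\eta$ on grade $\ell$, and put $U_\ell=\sum_i\|y^{e_i}_\ell\|^2$. Then $J_my^\eta_\ell=-Sy^\eta_{\ell-m}$ for $m\geq1$, and $J^a_0y^\eta_\ell=y^{S^a\eta}_\ell-S^ay^\eta_\ell$. The formula for $L_0$ gives
$$
\ell\,U_\ell\leq CU_\ell+2h\sum_{j<\ell}U_j ,
$$
and hence $\sum_{j\leq\ell}U_j\leq C(1+\ell)^{2h}$.

Split the left hand side of \eqref{eq:Lambda} at grade $\ell=N^{3/2}\log^2N$. By part (a), with $\delta=N^{-3/2}$, the contribution of the higher grades tends to zero. The contribution of the lower grades is at most $C\ell^h\|w_s\|$. So $\|w_s\|\geq C^{-1}\ell^{-h}$, which proves (d).

\section{Proof of Proposition~\ref{prop:probe}}
\label{app:B}

The estimates of Appendix~\ref{app:A} do not control modes much higher than $N$. We now need to know that such modes are only excited near the point $\theta=0$. The energy away from this point is measured by
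\begin{equation}
\label{eq:P}
P=L_0-\frac12(L_1+L_{-1})=\frac1{2\kappa}\sum_{l\geq0}(J_l-J_{l+1})^*\cdot(J_l-J_{l+1})\geq0 ,
\end{equation}
which corresponds to the vector field $(1-\cos\theta)\,\partial_\theta$.

\begin{lemma}
\label{lem:P}
For fixed $w\in\cH^0_\lambda\otimes V$ we have $\la w_s,Pw_s\ra\lesssim(Ns)^{-2h}$, uniformly in $0<s\leq\frac12$.
\end{lemma}
\begin{proof}
The spin cancels from second differences, so $[P,\tJ_l]=-l(\tJ_l-\frac12\tJ_{l+1}-\frac12\tJ_{l-1})$. Writing $W_l=\tJ_{-l}\cdot\tJ_{l+1}$ we find
$$
[H,P]=\frac1{2\kappa}\sum_{l\geq0}\big((l+1)\alpha_{l+1}-l\alpha_l\big)(W_l-W_l^*).
$$
The coefficients are at most $(1+l/N)\alpha_l$ in absolute value. Splitting the sum at $l=N\log^2N$ gives
$$
|\la y,[H,P]y'\ra|\lesssim\|H^{1/2}y\|\|H^{1/2}y'\|+N^{-10}\|(1+L_0)^{1/2}y\|\|(1+L_0)^{1/2}y'\| .
$$
We insert this into the identity
$$
\la w_s,Pw_s\ra=\la w_s,e^{-sH}Pw\ra+\int_0^s\la w_{2s-s'},[H,P]w_{s'}\ra\,ds' .
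$$
The first term is $\lesssim(Ns)^{-2h}$ by Proposition~\ref{prop:estimates}(c), and the terms involving $L_0$ are negligible by Proposition~\ref{prop:estimates}(a). Finally $\|H^{1/2}w_s\|\leq s^{-1/2}\|w_{s/2}\|\lesssim s^{-1/2}(Ns)^{-h}$. Since $h<\frac12$ this is integrable at zero, and the integral is $\lesssim(Ns)^{-2h}$.
\end{proof}

Let $\cF$ be the Fock space of $nk$ complex fermions, with modes $\psi_r(u)$ for $r\in\ZZ+\frac12$ and $u\in\CC^n\otimes\CC^k$. They satisfy $[J^a_m,\psi_r(u)]=\psi_{r+m}(\tau^au)$ and $\|\sum b_r\psi_r(u)\|\leq\|b\|_{\ell^2}\|u\|$. We have $\cF=\bigoplus\cH_\lambda\otimes\cC_\lambda$, and the Virasoro operators of $\cF$ are $L^\cF_m=L_m+L^\cC_m$, where $L_m^\cC$ acts on the multiplicity spaces $\cC_\lambda$. The analogue of \eqref{eq:P} is
\begin{equation}
\label{eq:PF}
P^\cF=P+P^\cC=\frac12\sum_\chi\sum_{r>0}\big(r+\tfrac12\big)(\chi_r-\chi_{r+1})^*(\chi_r-\chi_{r+1}).
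\end{equation}
Here $\chi_r$ runs over the annihilation operators $\psi_r(u)$ and $\psi_{-r}(u)^*$, for $u$ in an orthonormal basis.

By (P2), after rescaling $\phi$, we can choose an equivariant embedding of $\CC^n$ in $\CC^n\otimes\CC^k$ and unit eigenvectors $\omega\in\cC_\lambda$, $\omega'\in\cC_{\lambda'}$ of $L^\cC_0$ such that the compression of $\psi_r(u)$ from $\cH_\lambda\otimes\omega$ to $\cH_{\lambda'}\otimes\omega'$ is $\phi_{r+\sigma}(u)$. If the eigenvalues are $\epsilon$ and $\epsilon'$ then $\sigma=\epsilon'-\epsilon$. This fixes the number $\sigma$ of Section~\ref{sec:constants}.

On $\cF\otimes V$ put $H^\cF=H+L^\cC_0$. From \eqref{eq:expand} and $[L_0^\cF,\psi_r]=-r\psi_r$ we obtain
$$
[H^\cF,\psi_r(u)]=-r\psi_r(u)-\kappa^{-1}Z_r ,
$$
where, with $\psi^a_r=\psi_r(\tau^au)$,
\begin{equation}
\label{eq:Zr}
Z_r=\sum_{l>N}(1-\alpha_l)J^a_{-l}\psi^a_{r+l}+\sum_{l>N}(1-\alpha_l)\psi^a_{r-l}J^a_l-\sum_{l\in\ZZ}\alpha_lS^a\psi^a_{r+l}.
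\end{equation}
Let $y_s=e^{-sH^\cF}(w\otimes\omega')$ and $y'_s=e^{-sH^\cF}(w'\otimes\omega)$.

\begin{lemma}
\label{lem:Z}
Uniformly for $0<s<T$ and $|r|\leq N/2$ we have $|\la y_{T-s},Z_ry'_s\ra|\leq CN^2$ and
$$
|\la y_{T-s},(Z_{r+1}-2Z_r+Z_{r-1})y'_s\ra|\lesssim N^{-1/2-2h}s^{-h}(T-s)^{-h}.
$$
\end{lemma}
\begin{proof}
The Cauchy--Schwarz inequality gives
$$
|\la y,Z_ry'\ra|\leq CN^{1/2}\|(1+L^\cF_0)^{1/2}y\|\|(1+L_0^\cF)^{1/2}y'\| ,
$$
so the first estimate follows from Proposition~\ref{prop:estimates}(a).

For the second, put
$$
\|y\|_*=\|y\|+\|P^{1/2}y\|+\|(P^\cF)^{1/2}y\|+N^{-1}\|H^{1/2}y\| .
$$
We have $\|H^{1/2}y_s\|\leq\|H^{1/2}y_0\|\leq CN^{1/2}$, and $P^\cC$ acts only on the vector $e^{-sL_0^\cC}\omega'$. So Proposition~\ref{prop:estimates}(c) and Lemma~\ref{lem:P} show that $\|y_s\|_*\lesssim(Ns)^{-h}$, and the same holds for $y'_s$. It therefore suffices to prove that
\begin{equation}
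\label{eq:second}
|\la y,(Z_{r+1}-2Z_r+Z_{r-1})y'\ra|\leq CN^{-1/2}\|y\|_*\|y'\|_* .
\end{equation}

After summation by parts, the second difference of the first sum in \eqref{eq:Zr} is
$$
\sum_{l\geq N}\Big((1-\alpha_{l+1})(J^a_{-l}-J^a_{-l-1})+(\alpha_{l+1}-\alpha_l)J^a_{-l}\Big)\big(\psi^a_{r+l+1}-\psi^a_{r+l}\big).
$$
All the fermion modes here have index at least $N/2$. So by \eqref{eq:PF},
$$
\sum_{l\geq N}\|(\psi^a_{r+l+1}-\psi^a_{r+l})y'\|^2\leq\frac CN\la y',P^\cF y'\ra .
$$
On the other side, $\sum_l\|(J^a_l-J^a_{l+1})y\|^2\leq2\kappa\la y,Py\ra$ by \eqref{eq:P}, and
$$
\sum_l(\alpha_{l+1}-\alpha_l)^2\|J^a_ly\|^2\leq CN^{-2}\big(\la y,Hy\ra+N\|y\|^2\big).
$$
The Cauchy--Schwarz inequality gives \eqref{eq:second} for the first sum. The second sum is treated in the same way after taking adjoints. The second difference of the third sum is a bounded operator, whose norm is at most a constant times the $\ell^2$ norm of the second difference of $\alpha$. This is $O(N^{-1/2})$.
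\end{proof}

We can now prove the proposition. Define
$$
\varphi(s)=\sum_rf_re^{rs}\la y_{T-s},\psi_r(u)y'_s\ra .
$$
The choice of $\omega$ and $\omega'$ shows that $\varphi(0)-\varphi(T)=e^{-T\epsilon'}\Gamma_M(K)$, while
$$
\varphi'(s)=-\frac1\kappa\sum_rf_re^{rs}\la y_{T-s},Z_ry'_s\ra .
$$
Divide the generating function of the coefficients by $(z-1)^2$, writing
$$
f(e^sz)=z^{1/2}(b_0+b_1z)+(z-2+z^{-1})\sum_{|r|\leq M+1}q_rz^r .
$$
By \eqref{eq:l1} we have $\sum|q_r|\leq CM^2N^{T^2/4}$. The numbers $b_0$ and $b_1$ are determined by the value and derivative of $f(e^sz)$ at $z=1$. Since $|\rho(e^s)|=\sinh^2(s/2)\leq T^2$ and $T\leq e^{-2}$,
$$
|b_0|+|b_1|\leq CMT^{2M-2}\lesssim N^{-4}.
$$
Lemma~\ref{lem:Z} now gives
$$
|\varphi'(s)|\lesssim N^{-2}+N^{-1/2-2h+T^2/4}s^{-h}(T-s)^{-h}.
$$
Integrating over $0<s<T$ completes the proof of Proposition~\ref{prop:probe}.

\end{document}
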